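# Near-Optimal Algorithms for Stochastic Disjoint Paths and Vertex Cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each edge of a known undirected graph on $n$ vertices is realized independently with probability at least $p$, and an algorithm must decide in advance which edges to query. We show that $n\cdot\mathrm{polylog}(n)/(\varepsilon^5p)$ queries suffice to find a $(1-\varepsilon)$-approximate maximum family of vertex-disjoint paths between two terminal sets. The same number suffice for a $(1+\varepsilon)$-approximate minimum vertex cut separating any number of terminal sets. Both guarantees hold in expectation, up to an additive $n^{-3}$. For fixed $\varepsilon$ the query bound is optimal up to logarithmic factors. The two problems contain stochastic bipartite matching and stochastic vertex cover, in which the relevant paths have a single edge. In directed graphs, both need $\Omega(n^2/\log^2n)$ queries.

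Our main tool is a concentration theorem for percolation. In every directed or undirected graph, and for all edge probabilities, the maximum flow has Poisson-type concentration up to a factor $O(\log^2 n)$.

## 1 Introduction

In stochastic graph optimization, we are given a *base graph* $G=(V,E)$ and probabilities $p_e\ge p$. The *realized graph* $G^\star$ contains each edge $e$ independently with probability $p_e$. An algorithm chooses a set of edges, learns which of them are realized, and outputs a solution that must be feasible for $G^\star$. It is compared with $\mathsf{opt}$, the expected optimum of $G^\star$.

Two problems in this model are now well understood. For matching, a line of work starting with Blum et al. [BDH+15] has reached a $(1-\varepsilon)$-approximation with $O_\varepsilon(1/p)$ queries per vertex [Beh26, DGY26]. For vertex cover, after [BBD22, DDH23, DSX25], van den Brand et al. [BGP+26] obtained a $(1+\varepsilon)$-approximation with $O_\varepsilon(n/p)$ queries. They end by pointing to other fundamental graph problems as a largely open direction.

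Matching and vertex cover are local problems, and the proofs rely on this. At the other extreme, Goemans and Vondrák [GV06] showed that $O(n\log n/p)$ queries recover a spanning forest of $G^\star$ with high probability, and hence one path between two terminal sets. Between these extremes lie the problems of Menger's theorem: finding many disjoint paths of arbitrary length, and finding few vertices that meet all paths. To our knowledge, no $(1\pm\varepsilon)$-approximation with near-linearly many queries was known for either.

### 1.1 Our Results

Let $T_1,\dots,T_q\subseteq V$ be disjoint nonempty *terminal classes*. A *separator* is a vertex set, possibly containing terminals, whose deletion leaves no path between two different classes. For $q=2$, Menger's theorem says that the minimum size of a separator equals the maximum number of vertex-disjoint $T_1$–$T_2$ paths. In both theorems below, $G$ is undirected, $\varepsilon\in(0,1)$, and $\mathsf{opt}$ is the expected minimum size of a separator of $G^\star$.

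**Theorem 1.1.** *For $q=2$, there is a polynomial-time non-adaptive algorithm that makes $n\cdot\mathrm{polylog}(n)/(\varepsilon^5p)$ queries in expectation and outputs vertex-disjoint $T_1$–$T_2$ paths of $G^\star$. The expected number of paths is at least $(1-\varepsilon)\,\mathsf{opt}-n^{-3}$.*

**Theorem 1.2.** *For every $q$, there is a non-adaptive algorithm that makes $n\cdot\mathrm{polylog}(n)/(\varepsilon^5p)$ queries and always outputs a separator of $G^\star$. Its expected size is at most $(1+\varepsilon)\,\mathsf{opt}+n^{-3}$. For $q=2$, the algorithm runs in polynomial time.*

Bipartite matching is the case of Theorem 1.1 with $V=T_1\cup T_2$. Vertex cover in general graphs is the case of Theorem 1.2 in which each vertex is its own class. Hence $\Omega(n/p)$ queries are necessary for both problems [AKL16, BBD22]. In these special cases our bounds are weaker than the known ones by logarithmic factors. Paths and cuts between two nonadjacent vertices $s,t$ are also covered: replace each of $s,t$ by one pendant terminal per incident edge.

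The restriction to undirected graphs is necessary.

**Theorem 1.3.** *In directed acyclic graphs with $q=2$ and $p=1/2$, a non-adaptive algorithm needs $\Omega(n^2/\log^2n)$ queries to approximate disjoint paths within any constant factor, or the minimum separator within a factor $1.1$.*

### 1.2 Our Techniques

**The plan.** We follow the strategy of [BGP+26]. We show that a good query set could be chosen from a small family if $G^\star$ were known, and then use concentration to argue that knowing $G^\star$ does not help. Long paths create an obstacle at each step.

**Containers for separators.** A separator $S$ may have far fewer than $n$ vertices, yet it assigns every vertex to a side. We must predict the base edges joining different sides from much less than $|S|$ bits. We split $G$ into nearly biregular expanders. In each one, the smaller side contains few high-degree vertices. Three rounds of the Kleitman–Winston procedure [KW82] then give a short *fingerprint*. It determines a sparse *container* holding all the crossing edges, once a few more vertices are deleted.

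**Concentration.** The size of a vertex cover has a certificate with few vertices, and this suffices for concentration [BGP+26]. In contrast, a few disjoint paths can use all $n$ vertices, and near a percolation threshold very many edges can be pivotal. Nevertheless, we prove the following. In a directed graph we take $q=2$, and a separator must meet all directed paths from $T_1$ to $T_2$.

**Theorem 1.4.** *Let the edges of a directed or undirected simple graph on $n\ge3$ vertices be realized independently with arbitrary probabilities. Let $Z$ be the minimum size of a separator of the realized graph. Put $\mu=\mathbb EZ$, $\bar\mu=\mu+n^{-5}$ and $\beta=10368\ln^2n$. Then*
$$\ln\mathbb E\,e^{\lambda(Z-\mu)}\le\beta\lambda^2\bar\mu\qquad\text{for }|\lambda|\le1/\beta. \tag{1}$$
*Moreover, $\operatorname{Var}Z\le\beta\bar\mu/4$, and for all $t\ge0$,*
$$\Pr[|Z-\mu|\ge t]\le2\exp\left(-\frac{t^2}{2\beta(2\bar\mu+t)}\right).$$

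The theorem also applies to edge-disjoint paths (Remark 4.2). Fluctuation bounds for maximum flows were known on lattices, where one can control the size of a minimum cutset [RT10, Zha18]. We know of no such bound for arbitrary graphs and probabilities.

The proof bounds the sum of squared influences of the edges by $O(\bar\mu\log n)$. It uses a weighted form of the cluster identity of Aizenman, Kesten and Newman [AKN87]; see also [GGR88, Hut20]. This bound survives conditioning on edges, so we can apply it at every step while exposing edges in random order. Applying such inequalities along a random process is an idea from the analysis of Boolean functions [EG22, EWW23].

**From cuts to paths.** As in stochastic matching [BFHR19], we weight each edge by the probability that an optimal solution uses it. We arrange for the container to have weight $O(\varepsilon)\,\mathsf{opt}$. Since it is chosen independently of $G^\star$, few optimal paths pass through it. All other paths meet a separator about as small as that of the queried graph.

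**Roadmap.** Section 2 describes the algorithms. Section 3 analyzes them assuming Theorem 1.4, which is proved in Section 4. The appendices contain the expander decomposition and the proof of Theorem 1.3.

## 2 The Algorithms

### 2.1 Notation and Terminology

We identify subgraphs of $G$ with their edge sets. For $x\subseteq E$, let $S(x)$ be a minimum separator of $x$, chosen by a fixed rule, and let $\tau(x)=|S(x)|$. Adding an edge increases $\tau$ by $0$ or $1$. Within a specified graph, $N(W)$ is the set of neighbors of $W$, $\deg(v,W)$ is the number of neighbors of $v$ in $W$, and $E(W,W')$ is the set of edges between $W$ and $W'$.

In Sections 2 and 3 we assume that $n$ is large and $1/n\le\varepsilon\le1/5$. If $n$ is bounded or $\varepsilon<1/n$, we can query every edge. We prove the theorems with error $5\varepsilon$, which suffices after rescaling.

### 2.2 Pieces, Containers and Fingerprints

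A *piece* is a bipartite subgraph $H$ with at least one edge, together with numbers $D\ge d\ge1$. Its sides are the *hubs* $X$ and the *leaves* $Y$. With $\operatorname{vol}(W)=D|W\cap X|+d|W\cap Y|$, we require that $\deg_H(v)\le2\operatorname{vol}(v)$ for every vertex $v$, and that
$$|E_H(W,\overline W)|\ge\phi\min\{\operatorname{vol}(W),\operatorname{vol}(\overline W)\}\qquad\text{for all }W\subseteq V(H). \tag{2}$$

**Lemma 2.1.** *For some $\phi=\Omega(1/\log^3n)$ with $\phi\le1$, the edges of any graph on $V$ can be partitioned into pieces in polynomial time. Each vertex lies in $O(\log^2n)$ pieces, and each $D$ is at most the maximum degree of the graph.*

The proof is in Appendix A. Our algorithms apply the lemma to $O(\log n)$ edge-disjoint subgraphs. Fix $\Lambda=O(\log^4n)$ so that every vertex lies in at most $\Lambda/\lceil\log_2n\rceil$ pieces in total. Set
$$\gamma=\frac{\varepsilon^2}{8\beta\Lambda\ln n},\qquad\Theta_0=\frac{2200\ln n}{\gamma\phi},\qquad\Theta=\frac{1260\,\Theta_0}{\gamma\phi^3},\qquad\Gamma=\frac{2700\,\Theta\Lambda}{\varepsilon\phi^3}.$$
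Thus $\Gamma=\mathrm{polylog}(n)/\varepsilon^5$.

A piece is *dense* if $pd\ge\Gamma$, and *sparse* otherwise. Let $E_{\rm dense}$ and $E_{\rm sparse}$ be the corresponding edge sets. Each algorithm gives every dense piece a *rate* $\rho\in[\Gamma/d,\,p]$. For that piece we put $\theta=\Theta_0/\rho$ and $\Delta=\Theta/\rho$, so that
$$1\le\theta\le\Delta/2\qquad\text{and}\qquad\Delta\le\phi d/2.$$
By (2), each leaf of a dense piece has degree at least $\phi d\ge2$. Hence there are at least two hubs, and (2) gives each hub degree at least $\phi D$.

**The container of a dense piece.** Given sets $\Phi_1,\Phi_3\subseteq Y$ and $\Phi_2\subseteq X$, define, within $H$,
$$\begin{aligned}
X_1&=X\setminus N(\Phi_1),&Y_1&=\{y\in Y:\deg(y,X_1)<\Delta\},\\
Y_2&=(Y\setminus Y_1)\setminus N(\Phi_2),&X_2&=\{u\in X:\deg(u,Y_2)<\Delta\},\\
X_3&=X_2\setminus N(\Phi_3),&Y_3&=\{y\in Y_1:\deg(y,X_3)<\Delta\}.
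\end{aligned}$$
The container is $K_H=E(X_1,Y_1)\cup E(X_2,Y_2)\cup E(X_3,Y_3)$. For any choice of the three sets,
$$|K_H|\le\Delta(2|Y_1|+|X_2|)\le2\Delta|V(H)|. \tag{3}$$

**The fingerprint of a dense piece.** The following procedure takes sets $I\subseteq U$ on one side of $H$ and a set $J$ on the other.

> **Prune$(U,I,J)$**
> 1. Let $J_0=\{v\in J:\deg(v,I)\ge\theta\}$ and $\Phi=\varnothing$.
> 2. While some $v\in J\setminus J_0$ has $\deg(v,U\setminus N(\Phi))\ge\Delta$, add $v$ to $\Phi$.
> 3. Return $\Phi$ and $P=J_0\cup(I\cap N(\Phi))$.

Given a partition $V(H)=A\cup S\cup B$ with $\operatorname{vol}(A)\le\operatorname{vol}(B)$, compute in order
$$\begin{aligned}
(\Phi_1,P_1)&=\text{Prune}(X,\ B\cap X,\ A\cap Y),\\
(\Phi_2,P_2)&=\text{Prune}(Y\setminus Y_1,\ B\cap(Y\setminus Y_1),\ A\cap X),\\
(\Phi_3,P_3)&=\text{Prune}(X_2,\ A\cap X_2,\ B\cap Y_1).
\end{aligned}$$
The fingerprint of the partition is $(\Phi_1,\Phi_2,\Phi_3)$. Its *discarded set* is $P_H=P_1\cup P_2\cup P_3$.

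**The fingerprint of a subgraph.** Given $x\subseteq E$, label each component of $x-S(x)$ by $i-1$ if it meets $T_i$, and by $0$ if it contains no terminal. Consider a dense piece $H$ and one of the $\lceil\log_2n\rceil$ bit positions of a label. That bit splits $V(H)\setminus S(x)$ into two sets $A,B$, named so that $\operatorname{vol}(A)\le\operatorname{vol}(B)$. Compute the fingerprint of this partition.

Let $\Phi(x)$ record all these fingerprints as a set of quadruples (piece, bit position, index in $\{1,2,3\}$, vertex on the appropriate side). There are at most $3\Lambda n\le n^2$ possible quadruples. Any set $\Phi$ of quadruples determines one container for each dense piece and bit position. We write $K(\Phi)$ for their union.

### 2.3 Description of the Algorithms

> **Algorithm Cut**
> 1. Partition $E$ into pieces. Give each dense piece the rate $\rho=p$.
> 2. Sample an independent copy $x'$ of $G^\star$.
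> 3. Query $Q=E_{\rm sparse}\cup K(\Phi(x'))$.
> 4. Return a minimum separator of $(G^\star\cap Q)\cup(E\setminus Q)$.

For $q=2$, fix a polynomial-time rule that selects a maximum family of disjoint $T_1$–$T_2$ paths in a graph.

> **Algorithm Paths**
> 1. Sample $n^{11}$ independent copies of $G^\star$. Let $w_e$ be $n^{-5}$ plus the fraction of copies whose selected paths use $e$.
> 2. Partition each nonempty set $\{e:2^{-j-1}<w_e\le2^{-j}\}$, for $j\in\mathbb Z$, into pieces. Give each dense piece the rate $\rho=\Gamma/d$.
> 3. Let $Q$ contain $E_{\rm sparse}$, and each edge of a dense piece independently with probability $\rho/p$. Query $Q$.
> 4. Return a maximum family of disjoint $T_1$–$T_2$ paths in $G^\star\cap Q$.

**Claim 2.2.** *Both outputs are feasible for $G^\star$. Cut makes at most $4\Gamma\Lambda n/p$ queries, and Paths makes at most $2\Gamma\Lambda n/p$ in expectation. For $q=2$, both run in polynomial time.*

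*Proof.* Cut separates a supergraph of $G^\star$, and Paths works in a subgraph of it. A piece has at most $2d|Y|$ edges. So a sparse piece contributes at most $2\Gamma|Y|/p$ queries, as does a dense piece in Paths in expectation. In Cut, (3) gives $|K(\Phi(x'))|\le2\Theta\Lambda n/p$. For $q=2$, separators and paths are found by maximum flow. ∎

## 3 Analysis of the Algorithms

We treat the two algorithms together. For Cut, let $x=G^\star$. For Paths, condition on the weights $w$ and let $x=G^\star\cap Q$. In both cases, the edges of $x$ are independent, and each edge of a dense piece is present with probability at least its rate.

### 3.1 Two properties of the random subgraph

Fix a dense piece $H$ and a set $I$ on one of its sides. A vertex on the other side is *blind* to $I$ if it has at least $\theta$ edges of $H$ to $I$ and none of them is in $x$.

For an integer $k\ge1$, let $\mathcal I_k$ consist of the following sets:

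- $W$ and $X\setminus W$, where $W\subseteq X$ and $|W|\le k$;
- $(Y\setminus Y_1)\setminus W$, where $W\subseteq Y$, $|W|\le k$, and $Y_1$ is defined from some $\Phi_1$ with $|\Phi_1|\le k$.

**Lemma 3.1.** *With probability at least $1-n^{-10}$, every dense piece satisfies the following.*

(a) *If $V(H)=A\cup S\cup B$ is a partition with $\operatorname{vol}(A)\le\operatorname{vol}(B)$ and no edge of $x$ between $A$ and $B$, then $|A\cap X|\le8|S|/\phi$.*

(b) *For every $k\ge1$ and $I\in\mathcal I_k$, at most $40k\ln n/\Theta_0$ vertices are blind to $I$.*

*Proof.* Both properties are preserved by adding edges. So, for a given piece, we may assume that $x$ is a subgraph of $H$ containing each edge with probability exactly $\rho$.

Let $W$ be nonempty with $\operatorname{vol}(W)\le\operatorname{vol}(\overline W)$. By (2) and a Chernoff bound, at least $\rho\phi\operatorname{vol}(W)/2$ edges of $x$ leave $W$, except with probability $e^{-\phi\Gamma|W|/8}\le n^{-20|W|}$. Also, a given vertex has degree at most $4\rho D$ in $x$, except with probability $e^{-2\rho D/3}\le n^{-20}$. Suppose all these events hold. In (a), every edge of $x$ leaving $A$ ends in $S$, so $\rho\phi\operatorname{vol}(A)/2\le4\rho D|S|$. This gives (a).

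For a fixed $I$, vertices are blind independently, each with probability at most $e^{-\rho\theta}=e^{-\Theta_0}$. Let $j=\lceil40k\ln n/\Theta_0\rceil$. The probability that at least $j$ vertices are blind is at most
$$n^je^{-\Theta_0j}\le e^{-\Theta_0j/2}\le n^{-20k}.$$
Moreover, $|\mathcal I_k|\le3(n+1)^{2k}\le n^{4k}$. A union bound over all the events above, in at most $n^2$ pieces, completes the proof. ∎

Call $x$ *typical* if it satisfies the conclusion of Lemma 3.1.

### 3.2 Bounding the fingerprint and the container

**Lemma 3.2.** *Let $H$ be a dense piece. Let $V(H)=A\cup S\cup B$ be a partition with $\operatorname{vol}(A)\le\operatorname{vol}(B)$ and no edge of $x$ between $A$ and $B$. Then $K_H$ contains every edge of $H$ between $A\setminus P_H$ and $B\setminus P_H$. If $x$ is typical and $s=|S|$, then also*
$$|\Phi_1|+|\Phi_2|+|\Phi_3|\le\gamma s,\qquad|P_H|\le\gamma s,\qquad|K_H|\le\frac{448\,\Delta sD}{\phi^3d}.$$

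*Proof.* After Prune$(U,I,J)$, we have $I\setminus P\subseteq U\setminus N(\Phi)$, and every vertex of $J\setminus P$ has fewer than $\Delta$ neighbors in $U\setminus N(\Phi)$. Consider an edge between a hub $u$ and a leaf $y$, both outside $P_H$.

- If $u\in B$ and $y\in A$, the first call gives $u\in X_1$ and $y\in Y_1$.
- If $u\in A$ and $y\in B\setminus Y_1$, the second call gives $u\in X_2$ and $y\in Y_2$.
- If $u\in A$ and $y\in B\cap Y_1$, the second call gives $u\in X_2$. The third then gives $u\in X_3$ and $y\in Y_3$.

This proves the first assertion.

Now let $x$ be typical. If $s=0$, then $A$ contains no hub by Lemma 3.1(a). A leaf in $A$ would be blind to $X\in\mathcal I_1$, which (b) excludes. So $A$ is empty, and hence so are the fingerprint, $P_H$ and $K_H$. Assume from now on that $s\ge1$.

Each iteration of Prune adds at least $\Delta-\theta\ge\Delta/2$ new vertices of $U\setminus I$ to $N(\Phi)$. It adds fewer than $\theta$ vertices of $I$. Therefore
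$$|\Phi|\le\frac{2|U\setminus I|}{\Delta},\qquad|I\cap N(\Phi)|\le\theta|\Phi|,\qquad|U\cap N(\Phi)|\le2|U\setminus I|. \tag{4}$$
In each of our three calls, no edge of $x$ joins $I$ to $J$, so every vertex of $J_0$ is blind to $I$. Put $k=\lfloor9s/\phi\rfloor$. We will check that $I\in\mathcal I_k$ in each call. Lemma 3.1(b) then gives $|J_0|\le\gamma s/6$.

*First call.* By Lemma 3.1(a), $|U\setminus I|=|X\setminus B|\le9s/\phi$, so $I\in\mathcal I_k$. By (4),
$$|\Phi_1|\le\frac{18s}{\phi\Delta},\qquad|N(\Phi_1)|\le\frac{18s}\phi,\qquad|P_1|\le\frac{\gamma s}6+\theta|\Phi_1|\le s.$$
Each leaf of $Y_1$ has at least $\phi d-\Delta\ge\phi d/2$ neighbors in $N(\Phi_1)$. Hubs have degree at most $2D$, so
$$|Y_1|\le\frac{72sD}{\phi^2d}.$$

*Second call.* All leaves of $A\setminus P_1$ lie in $Y_1$. Hence $U\setminus I\subseteq S\cup P_1$ has at most $2s$ vertices. As $|\Phi_1|\le k$, we get $I\in\mathcal I_k$. By (4), $|\Phi_2|\le4s/\Delta$ and
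$$|Y\setminus Y_2|\le|Y_1|+4s\le\frac{76sD}{\phi^2d}.$$
Each hub of $X_2$ has at least $\phi D/2$ neighbors in $Y\setminus Y_2$. Leaves have degree at most $2d$, so $|X_2|\le304s/\phi^3$.

*Third call.* Here $|I|\le|A\cap X|\le8s/\phi$, so $I\in\mathcal I_k$. By (4), $|\Phi_3|\le608s/(\phi^3\Delta)$.

In total, $\theta\sum_i|\Phi_i|\le630\,\theta s/(\phi^3\Delta)=\gamma s/2$. This bounds the fingerprint, since $\theta\ge1$. It also gives $|P_H|\le3\cdot\gamma s/6+\gamma s/2=\gamma s$. The bound on $|K_H|$ follows from (3). ∎

**Corollary 3.3.** *If $x$ is typical, then $|\Phi(x)|\le\gamma\Lambda\,\tau(x)$ and*
$$\tau\big(x\cup(E_{\rm dense}\setminus K(\Phi(x)))\big)\le(1+\varepsilon)\,\tau(x).$$

*Proof.* Over all pieces and bit positions, the numbers $s=|S(x)\cap V(H)|$ sum to at most $\Lambda\tau(x)$. This bounds $|\Phi(x)|$. It also shows that the union $P$ of all discarded sets has at most $\gamma\Lambda\tau(x)\le\varepsilon\tau(x)$ vertices.

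Delete $S(x)\cup P$. Every remaining edge of $x$ joins equal labels. A remaining dense edge whose labels differ must differ in some bit, so it lies in $K(\Phi(x))$. Thus labels are constant on the components of what remains of $x\cup(E_{\rm dense}\setminus K(\Phi(x)))$. Different classes have different labels, so $S(x)\cup P$ is a separator. ∎

### 3.3 Taking the fingerprint from an independent sample

The next fact is a standard change-of-measure bound. We use it here and in Section 4.

**Lemma 3.4.** *Let $\Omega$ be a finite set. For each $W\subseteq\Omega$, let $\xi_W$ be a random variable with $\mathbb Ee^{\xi_W}\le1$. Let $\mathbf W\subseteq\Omega$ be random, with arbitrary dependence on these variables. Then, for $a\in(0,1)$,*
$$\mathbb E\,\xi_{\mathbf W}\le\ln(1/a)\,\mathbb E|\mathbf W|+a|\Omega|.$$

*Proof.* By Jensen's inequality,
$$\mathbb E\big[\xi_{\mathbf W}+|\mathbf W|\ln a\big]\le\ln\mathbb E\sum_Wa^{|W|}e^{\xi_W}\le|\Omega|\ln(1+a)\le a|\Omega|.\qquad∎$$

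**Lemma 3.5.** *Let $x'$ be an independent copy of $x$, and let $K=K(\Phi(x'))$. Then*
$$\mathbb E\,\tau\big(x\cup(E_{\rm dense}\setminus K)\big)\le(1+4\varepsilon)\,\mathbb E\tau(x)+n^{-4}.$$

*Proof.* For a fixed set $\Phi$ of quadruples, let $Z_\Phi=\tau(x\cup(E_{\rm dense}\setminus K(\Phi)))$ and $\mu_\Phi=\mathbb EZ_\Phi$. The left side of the lemma equals $\mathbb E\mu_{\Phi(x')}=\mathbb E\mu_{\Phi(x)}$.

The graph defining $Z_\Phi$ has independent edges, some of probability $1$. By (1) with $\lambda=-\varepsilon/\beta$, the variables
$$\xi_\Phi=\frac\varepsilon\beta\big((1-\varepsilon)\mu_\Phi-Z_\Phi-n^{-5}\big)$$
satisfy $\mathbb Ee^{\xi_\Phi}\le1$. Apply Lemma 3.4 to $\mathbf W=\Phi(x)$, with $|\Omega|\le n^2$ and $a=n^{-8}$. This gives
$$(1-\varepsilon)\,\mathbb E\mu_{\Phi(x)}\le\mathbb EZ_{\Phi(x)}+n^{-5}+\frac\beta\varepsilon\big(8\ln n\cdot\mathbb E|\Phi(x)|+n^{-6}\big).$$
By Lemma 3.1 and Corollary 3.3,
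$$\mathbb EZ_{\Phi(x)}\le(1+\varepsilon)\mathbb E\tau(x)+n^{-9},\qquad\mathbb E|\Phi(x)|\le\gamma\Lambda\,\mathbb E\tau(x)+n^{-8}.$$
By the choice of $\gamma$, and since $\varepsilon\ge1/n$, we obtain
$$(1-\varepsilon)\,\mathbb E\mu_{\Phi(x)}\le(1+2\varepsilon)\,\mathbb E\tau(x)+n^{-4}/2.$$
Dividing by $1-\varepsilon$ proves the lemma. ∎

### 3.4 Proofs of the main theorems

*Proof of Theorem 1.2.* Cut returns a minimum separator of $G^\star\cup(E_{\rm dense}\setminus K(\Phi(x')))$. Apply Lemma 3.5 with $x=G^\star$, together with Claim 2.2. ∎

*Proof of Theorem 1.1.* Let $f_e$ be the probability that the selected paths of $G^\star$ use $e$. By Hoeffding's inequality, $w_e\ge f_e$ for all $e$, except with probability $n^2e^{-2n}$. Fix weights with this property, and let $K$ be as in Lemma 3.5.

We first bound $w(K)=\sum_{e\in K}w_e$. Disjoint paths use at most two edges at a vertex, so the total weight at each vertex is at most $3$. The $j$-th weight class therefore has maximum degree at most $6\cdot2^j$. By Lemma 2.1, every edge of a piece has $w_e\le6/D$. Since $\Delta=\Theta d/\Gamma$, Lemma 3.2 shows that for typical $x'$,
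$$w(K_H)\le\frac6D\cdot\frac{448\,\Delta sD}{\phi^3d}=\frac{2688\,\Theta s}{\phi^3\Gamma}\le\frac{\varepsilon s}\Lambda.$$
Summing over pieces and bit positions gives $w(K)\le\varepsilon\tau(x')$. Hence $\mathbb E\,w(K)\le\varepsilon\,\mathbb E\tau(x)+2n^{-9}$.

The set $K$ is independent of $G^\star$. So the expected number of selected paths of $G^\star$ that use an edge of $K$ is at most $\mathbb E\sum_{e\in K}f_e\le\mathbb E\,w(K)$. The other selected paths lie in $G^\star\setminus K$. This graph is contained in $x\cup(E_{\rm dense}\setminus K)$, because all sparse edges are queried. By Menger's theorem and Lemma 3.5,
$$\mathsf{opt}\le\mathbb E\,\tau\big(x\cup(E_{\rm dense}\setminus K)\big)+\mathbb E\,w(K)\le(1+5\varepsilon)\,\mathbb E\tau(x)+2n^{-4}.$$
The algorithm returns $\tau(x)$ paths. Averaging over $w$, their expected number is at least $(1-5\varepsilon)\,\mathsf{opt}-n^{-3}$. Claim 2.2 gives the remaining assertions. ∎

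## 4 Concentration Bound for Minimum Separator Size

We now prove Theorem 1.4. Let $x$ be the realized graph, and let $x_e$ be the indicator of $e\in x$. The *influence* of an edge is
$$\operatorname{Inf}_e=\Pr\big[\tau(x\cup\{e\})>\tau(x\setminus\{e\})\big].$$
We defer the proof of the following lemma to Section 4.1.

**Lemma 4.1.** *For all probabilities $p_e\in[0,1]$,*
$$\sum_ep_e(1-p_e)\operatorname{Inf}_e^2\le864\,\bar\mu\ln n.$$

We will also use the fact that $e^z\le1+z+z^2$ for $|z|\le1$. It implies
$$\mathbb Ee^{\zeta}\le e^{\mathbb E\zeta^2}\qquad\text{whenever }\mathbb E\zeta=0\text{ and }|\zeta|\le1. \tag{5}$$

*Proof of Theorem 1.4.* Expose the $m\le n^2$ edges in a uniformly random order. Let $\mathcal F_j$ record the identities and states of the first $j$ edges, and put $M_j=\mathbb E[Z\mid\mathcal F_j]+n^{-5}$.

Given $\mathcal F_j$, the edges are still independent, with the exposed ones having probability $0$ or $1$. So Lemma 4.1 applies to the conditional influences $\operatorname{Inf}_e^{(j)}$, with $M_j$ in place of $\bar\mu$. The next edge $e$ is uniform among $m-j$ edges, and
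$$M_{j+1}-M_j=(x_e-p_e)\operatorname{Inf}^{(j)}_e.$$
Thus $|M_{j+1}-M_j|\le1$, and
$$\mathbb E\big[(M_{j+1}-M_j)^2\mid\mathcal F_j\big]\le b_jM_j,\qquad\text{where }b_j=\frac{864\ln n}{m-j}.$$
We have $\sum_{j<m}b_j\le864\ln n\,(1+2\ln n)\le\beta/4$. Since $\mathbb EM_j=\bar\mu$, summing gives the variance bound.

By (5), for $|\alpha|\le1$,
$$\mathbb E\big[e^{\alpha M_{j+1}}\mid\mathcal F_j\big]\le e^{(\alpha+b_j\alpha^2)M_j}. \tag{6}$$
Given $|\lambda|\le1/\beta$, define $\lambda_m=\lambda$ and $\lambda_j=\lambda_{j+1}+b_j\lambda_{j+1}^2$. Backward induction shows that
$$\lambda\le\lambda_j\le\lambda+4\lambda^2\sum_{i\ge j}b_i\le\lambda+\beta\lambda^2,$$
because these inequalities imply $|\lambda_j|\le2|\lambda|\le1$. Applying (6) repeatedly gives
$$\mathbb Ee^{\lambda M_m}\le e^{\lambda_0M_0}\le e^{(\lambda+\beta\lambda^2)\bar\mu}.$$
As $M_m-\bar\mu=Z-\mu$, this is (1). The tail bound follows from Markov's inequality with $\lambda=\pm t/(\beta(2\bar\mu+t))$. ∎

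### 4.1 Bounding the influences

*Proof of Lemma 4.1.* Let $\Sigma=\sum_ep_e(1-p_e)\operatorname{Inf}_e^2$ and $c_e=\operatorname{Inf}_e/12$. For a set $R$ of edges, define
$$h(R)=\sum_{e\in R}c_e(p_e-x_e).$$
In the undirected case, color each terminal class red or blue uniformly, independently of the other classes and of $x$. In the directed case, color $T_1$ red and $T_2$ blue.

**Three explorations.** Fix the coloring and an arbitrary set $S\subseteq V$. Let $L$ be the set of vertices reachable from a red terminal in $x-S$. Let $L'$ be the set of vertices that can reach a blue terminal in $x-S$. Define

- $R_1(S)$ to be the set of edges of $G-S$ with tail in $L$;
- $R_2(S)$ to be the set of edges of $G-S$ with head in $L'$;
- $R_3(S)=R_1(S)\cup R_2(S)$.

For an undirected edge, either endpoint counts as its tail or head.

Each of these is the set of edges inspected by an adaptive search. For $R_1$, search forward from the red terminals. For $R_2$, search backward from the blue terminals. For $R_3$, run one search after the other, inspecting no edge twice. Given the past, each newly inspected edge $e$ is present with probability $p_e$. By (5), the quantity
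$$\exp\Big(\pm h(R)-\sum_{e\in R}c_e^2p_e(1-p_e)\Big)$$
is a supermartingale as the inspected set $R$ grows. Hence, for each fixed $S$, each $i$ and either sign,
$$\mathbb E\exp\big(\pm h(R_i(S))-\Sigma/144\big)\le1.$$

Now take $S=S(x)$, and write $R_i=R_i(S(x))$. Lemma 3.4 with $\Omega=V$ and $a=n^{-6}$ gives
$$\pm\,\mathbb E\,h(R_i)\le\Sigma/144+6\mu\ln n+n^{-5}\le\Sigma/144+6\bar\mu\ln n. \tag{7}$$
This holds for every coloring, and so also on average over colorings.

**The edges inspected from both sides.** Since $S(x)$ is a separator, $L$ and $L'$ are disjoint. So $R_1\cap R_2$ consists of the base edges from $L$ to $L'$, and none of them is realized. Inclusion–exclusion gives
$$h(R_1)+h(R_2)-h(R_3)=\sum_{e\in R_1\cap R_2}c_ep_e. \tag{8}$$

With probability $(1-p_e)\operatorname{Inf}_e$, we have $e\notin x$ and $\tau(x\cup\{e\})>\tau(x)$. In that event, $S(x)$ is not a separator of $x\cup\{e\}$. In the directed case, $e$ therefore goes from $L$ to $L'$. In the undirected case, $e$ joins two components of $x-S(x)$ that contain different classes, and these classes have different colors with probability $1/2$. In both cases,
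$$\Pr[e\in R_1\cap R_2]\ge\tfrac12(1-p_e)\operatorname{Inf}_e.$$
So the right side of (8) has expectation at least $\Sigma/24$. By (7), the left side has expectation at most $\Sigma/48+18\bar\mu\ln n$. Hence $\Sigma\le864\,\bar\mu\ln n$. ∎

**Remark 4.2** (Edge-disjoint paths). Theorem 1.4 also holds for the maximum $s$–$t$ flow in a directed or undirected graph with $m\ge2$ independent unit-capacity edges, with $n$ replaced by $2m$. Represent each edge $e$ by an arc $e^-\to e^+$ of probability $p_e$. Add an arc $e^+\to f^-$ of probability $1$ whenever $f$ can follow $e$ in a walk. Let $T_1=\{e^-:e\text{ leaves }s\}$ and $T_2=\{e^+:e\text{ enters }t\}$. The maximum number of vertex-disjoint $T_1$–$T_2$ paths then equals the maximum flow.

## 5 Concluding Remarks

In undirected graphs, both sides of Menger's theorem can be approximated within $1\pm\varepsilon$ from nearly as few queries as matching and vertex cover require. We have not optimized the logarithmic factors, and we do not know whether $O_\varepsilon(n/p)$ queries suffice. We also do not know whether the factor $\log^2n$ in Theorem 1.4 can be replaced by a constant. A natural next problem is odd cycle transversal. There a pivotal edge has both endpoints in the same component, so identity (8) does not apply directly.

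## A Proof of Lemma 2.1

We use the standard recursive expander decomposition [KVV04]. Take a bipartite subgraph with at least half of the edges, say $m'$ of them. Give each non-isolated vertex a volume equal to its degree in this subgraph, rounded down to a power of two. Group the edges by the ordered pair of volumes of their endpoints. Each vertex lies in at most $\ell=1+\lceil\log_2n\rceil$ groups.

Leighton and Rao [LR99] give a polynomial-time algorithm that, for any vertex weights, finds a cut whose ratio $|E(W,\overline W)|/\min\{\operatorname{vol}(W),\operatorname{vol}(\overline W)\}$ is within a factor $O(\log n)$ of the minimum. Apply it to each group. If the ratio found is below $\phi_0=1/(8\ell^2)$, set the cut edges aside and recurse on both sides, keeping the volumes fixed. Otherwise the current part is a piece with $\phi=\Omega(\phi_0/\log n)$, whose hubs are the side with the larger volume per vertex. Parts consisting of one vertex are dropped.

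Charge each cut to its side of smaller total volume, at most $\phi_0\operatorname{vol}(v)$ to each vertex $v$. The volume of a group is at most $n^2$, so a vertex is charged at most $2\ell$ times per group. Hence at most $2\ell^2\phi_0\sum_v\operatorname{vol}(v)\le m'/2$ edges are set aside. At least a quarter of all edges have now been placed in pieces. Repeat $O(\log n)$ times on the remaining edges. ∎

## B Proof of Theorem 1.3

Let $k=2^\ell$. Take $2k$ disjoint directed paths with $\ell$ arcs each. The first $k$ start at the vertices of $T_1$ and end at $u_1,\dots,u_k$. The others start at $v_1,\dots,v_k$ and end at the vertices of $T_2$. Add all $k^2$ *middle arcs* $u_i\to v_j$. Then $n=2k(\ell+1)$, so $k=\Omega(n/\log n)$.

Call one of the $2k$ paths *live* if all its arcs are realized, which has probability $1/k$. With probability at least $e^{-2}$, exactly one path on each side is live, and the corresponding middle arc is then uniformly distributed. Thus $\mathsf{opt}\ge1/(2e^2)$. Each middle arc lies on a realized $T_1$–$T_2$ path with probability $1/(2k^2)$, so $\mathsf{opt}\le1/2$.

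Suppose an algorithm queries $\alpha k^2$ middle arcs in expectation. It can output at most $\alpha/2$ paths in expectation. A constant-factor approximation for disjoint paths therefore requires $\alpha=\Omega(1)$.

For separators, consider the event that exactly one path on each side is live, and that their middle arc is unqueried and absent. It has probability at least $(1-\alpha)/(2e^2)$. On this event $\tau(G^\star)=0$. But the output must be nonempty, because the observations are consistent with that arc being present. The expected output size is therefore at least
$$\mathsf{opt}+\frac{1-\alpha}{2e^2}\ge\Big(1+\frac{1-\alpha}{e^2}\Big)\mathsf{opt},$$
which exceeds $1.1\,\mathsf{opt}$ when $\alpha\le1/4$. ∎
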